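# Uniform Sobolev bounds and scattering for the fractional cubic and Hartree equations on ℝ² and ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapetanios, Rodrigo and Sohinger proved polynomial bounds on the growth of Sobolev norms for the defocusing fractional Schrödinger equation with cubic or Hartree nonlinearity, for $d\in\{2,3\}$ and $d/4<\alpha\le1$. For the cubic equation, and for all repulsive Hartree potentials, we prove that the norms are bounded uniformly in time and that every finite-energy solution scatters. This holds in the whole range of $\alpha$, without smallness or radial symmetry. For arbitrary nonnegative integrable potentials we prove a bound $\exp(C\sqrt{\log t})$ when $d=3$, or when $d=2$ and $\alpha>1/\sqrt2$. In the remaining cases we lower the polynomial exponent.

## 1. Introduction

We consider
$$i\partial_tu=(-\Delta)^\alpha u+(V*|u|^2)u,\qquad u(0)=u_0,\qquad x\in\mathbb R^d. \tag{1.1}$$
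Throughout, $d\in\{2,3\}$, $d/4<\alpha\le 1$, and $V$ is a finite, even, nonnegative measure with total mass $\|V\|$. The choice $V=\delta$ gives the cubic equation, and $V\in L^1$ gives the Hartree equation.

### Previous results

Kapetanios, Rodrigo and Sohinger [11, Theorems 1.1 and 1.2] proved that, for $s>d/2$ and $V=\delta$ or $V\in L^1$,
$$\|u(t)\|_{H^s}\le C(1+|t|)^{p+}\|u_0\|_{H^s},\qquad p=\frac{2s}{3(2\alpha-1)}\ \ (d=2),\qquad p=\frac{s}{4\alpha-3}\ \ (d=3). \tag{1.2}$$
Wang [21, §9] also obtained polynomial bounds for the cubic equation. For the Hartree equation with $d=2$ and $\alpha=1$, Sohinger [16] obtained $p=4s/7$.

Uniform bounds were known in cases where scattering was known. For $\alpha=1$ these include the cubic equation [4, 6, 7] and a class of repulsive Hartree potentials in dimension three [8]. For $\alpha<1$, the large-data scattering results we know of require radial data [9, 18, 21].

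### New results

Call $V$ **repulsive** if each distribution $z_j\partial_jV$ is a finite measure and $z\cdot\nabla V\le0$. The measure $\delta$ is repulsive, since $z_j\partial_j\delta=-\delta$. So is every radially nonincreasing $V\in L^1$, being a superposition of indicator functions of balls.

**Theorem 1.** Let $V$ be repulsive, for instance $V=\delta$. Let $s\ge\alpha$, $u_0\in H^s$ and $\|u_0\|_{H^\alpha}\le A$. Then
$$\sup_{t\in\mathbb R}\|u(t)\|_{H^s}\le C\|u_0\|_{H^s},\qquad \|u\|_{L^4(\mathbb R\times\mathbb R^d)}\le C,$$
where $C=C(d,\alpha,V,s,A)$. Moreover, $e^{it(-\Delta)^\alpha}u(t)$ converges in $H^s$ as $t\to\pm\infty$.

**Theorem 2.** Let $V$ be any finite, even, nonnegative measure, and let $s,u_0,A$ be as above. Then
$$\|u(t)\|_{H^s}\le C\big(\|u_0\|_{H^s}+R(t)^{s-\alpha}\|u_0\|_{H^\alpha}\big),$$
where $C=C(d,\alpha,V,s,A)$ and $R$ is as follows.

- **(a)** If $d=3$, or if $d=2$ and $\alpha>1/\sqrt2$, then $R(t)=\exp\big(c\sqrt{\log(2+|t|)}\big)$ with $c=c(d,\alpha)$.
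- **(b)** If $d=2$ and $\alpha\le1/\sqrt2$, then $R(t)=(1+|t|)^{\frac1{4\alpha^2-1}+\varepsilon}$ for any $\varepsilon>0$, and $C$ also depends on $\varepsilon$.

Theorem 1 replaces the growth factor in (1.2) by a constant, which is optimal. Theorem 2(a) gives growth slower than every power of $t$. In case (b) our bound for non-repulsive $V$ is still polynomial, but its exponent is less than three quarters of that in (1.2). Thus every case of (1.2) is improved, and the condition $s>d/2$ is relaxed to $s\ge\alpha$. We do not prove uniform bounds for non-repulsive $V$.

### Methods

Theorem 1 uses induction on energy, as in Bourgain [2] and Kenig–Merle [12]. In dimension two, wide wave packets are governed by the mass-critical NLS. We control them by Dodson's theorem [6], following the use of this limit by Killip–Stovall–Visan [13]. The minimal counterexample is excluded by an interaction virial identity, in the spirit of [4, 20]. Its kinetic term is positive by convexity of $|\xi|^{2\alpha}$, so Galilean invariance is not needed.

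Theorem 2 rests on a long-time smoothing estimate in which the weight is the solution itself. It is related to the bilinear virial estimates of [15]. We combine it with a recursion in frequency, an idea from Dodson's long-time Strichartz estimates [6]; see also [17].

## 2. Function spaces and local theory

Write $\omega(\xi)=|\xi|^{2\alpha}$, $D=-i\nabla$, $S(t)=e^{-it\omega(D)}$ and $s_c=d/2-\alpha\in[0,\alpha)$. Put
$$\mathcal N(f,g,h)=(V*(f\bar g))h,\qquad F(u)=\mathcal N(u,u,u),\qquad \mathcal IG(t)=\int_{t_0}^tS(t-t')G(t')\,dt'.$$
We abbreviate $L^q(I\times\mathbb R^d)$ to $L^q(I)$. Implicit constants may depend on $d,\alpha,V,s$ and on an $H^\alpha$ bound for the solutions considered.

Fix a smooth radial cutoff $\chi$, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|\le2$. The letters $K,M,N$ denote dyadic integers. Set $P_{\le N}=\chi(D/N)$, $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $u_N=P_Nu$.

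We use the Strichartz estimates ([3]; see [11, §3.1])
$$\|S(t)f\|_{L^4(\mathbb R)}\lesssim\||D|^{s_c/2}f\|_2,\qquad \|S(t)f\|_{L^{10/3}(\mathbb R)}\lesssim\|f\|_{H^\alpha}\quad(\text{the latter for }d=3). \tag{2.1}$$
We also use the bilinear estimate [11, Proposition 3.4]: if $f$ and $g$ have frequencies $\langle\xi\rangle\sim N$ and $\langle\xi\rangle\sim K$, with $K\le N$, then
$$\|S(t)f\,S(t)g\|_{L^2(\mathbb R)}\lesssim K^{s_c}(K/N)^{\alpha-1/2}\|f\|_2\|g\|_2. \tag{2.2}$$

We work in the $V^2$ space of Koch and Tataru (see [10]), denoted here by $Y$. For right-continuous $v:I\to L^2$, let
$$\|v\|_{Y(I)}^2=\sup_t\|v(t)\|_2^2+\sup_{t_0<\dots<t_m}\sum_k\|S(-t_k)v(t_k)-S(-t_{k-1})v(t_{k-1})\|_2^2,$$
and let $\|v\|_{X^s(I)}^2=\sum_NN^{2s}\|v_N\|_{Y(I)}^2$.

A *step wave* is a finite sum $\sum_k1_{I_k}(t)S(t)f_k$ over disjoint half-open intervals. It is an *atom* if $\sum\|f_k\|_2^2\le1$. We need three elementary facts.

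**(Y1)** We have $\|\langle D\rangle^sv\|_Y\lesssim\|v\|_{X^s}$, and atoms are bounded in $Y$. If $I$ is partitioned into intervals $I_i$, then $\|v\|_{Y(I)}^2\lesssim\sum_i\|v\|_{Y(I_i)}^2$.

**(Y2)** By $\ell^2$ duality, $\|\mathcal IG\|_{Y(I)}\lesssim\sup_{f\text{ atom}}\big|\int_I\langle G,f\rangle\,dt\big|$.

**(Y3)** If $\|v\|_Y\le1$, then $v=\sum_{j\ge0}v^j$, where $v^j$ is a step wave with $O(4^j)$ steps, each of $L^2$ norm $O(2^{-j})$. Fourier supports are preserved.

To prove (Y3), approximate $S(-t)v(t)$ by a step function that is reset whenever the error reaches $2^{-j}$, and take successive differences.

By (Y3), the estimates (2.1) extend to $Y$. In particular,
$$\|v\|_{L^4}\lesssim\||D|^{s_c/2}v\|_Y\lesssim\|v\|_{X^\alpha}. \tag{2.3}$$

Extend functions on $I$ by zero, and define
$$B(f,g)=\sup_{h\in\mathbb R^{1+d}}\|f\,g(\cdot-h)\|_{L^2_{t,x}}.$$
Convolving either argument with a finite measure increases $B$ by at most the total variation of that measure. For every pairing $\{i,j\},\{k,l\}$ of $\{1,2,3,4\}$,
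$$\Big|\int\langle\mathcal N(f_1,f_2,f_3),f_4\rangle\,dt\Big|\le\|V\|\,B(f_i,f_j)B(f_k,f_l). \tag{2.4}$$

If $v,w$ have frequencies $\sim N$ and $\sim K$, with $K\le N$, then
$$B(v,w)\lesssim K^{s_c}(K/N)^{\alpha-1/2}\log^2(2N/K)\,\|v\|_Y\|w\|_Y. \tag{2.5}$$
Indeed, normalize and apply (Y3). By (2.2), $B(v^i,w^j)\lesssim K^{s_c}(K/N)^{\alpha-1/2}$. By (2.1), $B(v^i,w^j)\lesssim(KN)^{s_c/2}2^{-(i+j)/2}$. Summing the smaller bound gives (2.5).

The projection $P_N\mathcal N$ vanishes if $P_{\le N/16}$ is applied to all three inputs. Hence (Y2) and (2.4) give
$$\|P_N\mathcal I\mathcal N(v^1,v^2,v^3)\|_Y\lesssim\sum_{(i,j,k)}\ \sum_{M>N/16}B(v^i_M,v^j)\sup_{f\text{ atom}}B(P_Nf,v^k), \tag{2.6}$$
where $(i,j,k)$ runs over the permutations of $(1,2,3)$.

**Lemma 3.** There are $\varepsilon_0,\theta>0$ such that, with $\|v\|_Z=\|v\|_{L^4}^\theta\|v\|_{X^\alpha}^{1-\theta}$, on every interval and for all $s\ge0$,
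$$\|\mathcal I\mathcal N(v^1,v^2,v^3)\|_{X^{s+\varepsilon_0}}\lesssim\sum_{(i,j,k)}\|v^i\|_{X^s}\|v^j\|_Z\|v^k\|_Z.$$

*Proof.* Let $f$ have frequency $\sim N$ and $\|f\|_Y\le1$. Since $\alpha>\max(s_c,1/2)$, summing (2.5) over the frequencies of $v$ gives $B(f,v)\lesssim N^{-\varepsilon}\|v\|_{X^\alpha}$ for some $\varepsilon>0$. By (2.3), also $B(f,v)\lesssim N^{s_c/2}\|v\|_{L^4}$. A geometric mean gives $B(f,v)\lesssim N^{-\varepsilon_0}\|v\|_Z$. Insert this bound in both factors of (2.6) and sum. ∎

Let
$$\Lambda(f)=\|f\|_2^2+\||D|^\alpha f\|_2^2+\tfrac12\int(V*|f|^2)|f|^2.$$

**Corollary 4.**

1. For $u_0\in H^\alpha$ there is a unique solution $u\in C(\mathbb R;H^\alpha)$ with finite $X^\alpha$ norm on bounded intervals. It depends continuously on $u_0$ in these norms and conserves mass and $\Lambda$.
2. If $u_0\in H^s$ with $s\ge\alpha$, $\|u\|_{L^4(I)}\le L$ and $t_0\in I$, then $\|u\|_{X^s(I)}\lesssim_L\|u(t_0)\|_{H^s}$. This applies in particular when $|I|\le1$. If $\Lambda(u)$ is small, then $\|u\|_{L^4(\mathbb R)}\le1$.
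3. Let solutions $u_n$ and functions $v_n$ be bounded in $X^\alpha(J_n)$, with $t_0=0\in J_n$. If $v_n-S(t)u_n(0)+i\mathcal IF(v_n)\to0$ in $X^\alpha(J_n)$, then $u_n-v_n\to0$ in $X^\alpha(J_n)$.

*Proof.* Since $H^\alpha\subset L^4$, we have $\|v\|_{L^4(I)}\lesssim|I|^{1/4}\|v\|_{X^\alpha}$. Lemma 3 therefore gives a contraction, with persistence of $H^s$ regularity, for a time depending only on $s$ and the $H^\alpha$ norm. The conservation laws follow by approximation with $H^\infty$ data, and they make the solution global.

For (2), divide $I$ into boundedly many intervals on which the $L^4$ norm is at most a small $\eta$. On each,
$$\|u\|_{X^\alpha}\le C\Lambda(u)^{1/2}+C\eta^{2\theta}\|u\|_{X^\alpha}^{3-2\theta}.$$
The norm is continuous in the endpoints of the interval, because each $S(-t)u_N$ is Lipschitz. A continuity argument bounds it. Then $\|u\|_Z$ is small, and Lemma 3 gives the $X^s$ bound. For small data, use $\|u\|_{X^\alpha}\lesssim\|u_0\|_{H^\alpha}+\|u\|_{X^\alpha}^3$.

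For (3), divide $J_n$ into boundedly many intervals on which $u_n$ and $v_n$ are small in $L^4$. On each, Lemma 3 gives $\|\mathcal I(F(u_n)-F(v_n))\|_{X^\alpha}\le\frac12\|u_n-v_n\|_{X^\alpha}$. Induct over the intervals. ∎

## 3. Proof of Theorem 1

Let $L(\lambda)$ be the supremum of $\|u\|_{L^4(\mathbb R)}$ over solutions with $\Lambda(u)\le\lambda$. Let $\lambda_c=\sup\{\lambda:L(\lambda)<\infty\}$, which is positive by Corollary 4(2).

It suffices to prove $\lambda_c=\infty$. Corollary 4(2) then gives $\|u\|_{X^s(\mathbb R)}\lesssim\|u_0\|_{H^s}$. So $S(-t)u(t)$ is bounded and has finite 2-variation in $H^s$, and hence has limits at $\pm\infty$.

Suppose from now on that $\lambda_c<\infty$.

### 3.1. Frames

For $d=2$, let $\mathcal O=\mathbb R^2\setminus\{0\}$ if $\alpha<1$, and $\mathcal O=\mathbb R^2$ if $\alpha=1$. On $\mathcal O$, the function $\omega$ is smooth with positive definite Hessian.

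A *large frame*, defined only for $d=2$, consists of sequences $\ell_n\to\infty$ and $\xi_n\to\xi_\infty\in\mathcal O$. It defines
$$(G_nU)(t,x)=\ell_n^{-1}e^{i(x\cdot\xi_n-t\omega(\xi_n))}\,U\Big(\frac t{\ell_n^2},\frac{x-t\nabla\omega(\xi_n)}{\ell_n}\Big).$$
This map is an isometry of $L^4_{t,x}$ and of $L^\infty_tL^2_x$. Its restriction to $t=0$ is a unitary operator $g_n$. If $u$ solves (1.1), then $U=G_n^{-1}u$ solves
$$i\partial_tU=\omega_n(D)U+(V_n*|U|^2)U, \tag{3.1}$$
where $V_n$ is the image of $V$ under $z\mapsto z/\ell_n$ and
$$\omega_n(\eta)=\ell_n^2\big[\omega(\xi_n+\eta/\ell_n)-\omega(\xi_n)-\nabla\omega(\xi_n)\cdot\eta/\ell_n\big].$$
The functions $\omega_n$ are convex and converge in $C^\infty_{\rm loc}$ to $\omega_\infty(\eta)=\frac12\eta\cdot\nabla^2\omega(\xi_\infty)\eta$. Write $S_n,S_\infty$ for the corresponding propagators, and $\Pi_n=\chi(D/\ell_n^{1/2})$.

The *trivial frame*, in either dimension, has $G_n=g_n=\mathrm{Id}$, $\ell_n=1$ and $\omega_n=\omega_\infty=\omega$.

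**Lemma 5.**

1. In a large frame, $S_n(t)\Pi_nf\to S_\infty(t)f$ in $L^4_{t,x}$ for every $f\in L^2$.
2. In any frame, if $v_n$ is bounded in $X^\alpha(J_n)$ and $E\subset\mathbb R^{1+d}$ is compact, then
$$\lim_{R\to\infty}\limsup_n\|1_EP_{>R}G_n^{-1}v_n\|_{L^2_{t,x}}=0.$$
3. In any frame, if solutions $w_n$ are bounded in $X^\alpha(\mathbb R)$ and $g_n^{-1}w_n(0)\rightharpoonup0$, then $G_n^{-1}w_n\to0$ in $L^2_{\rm loc}(\mathbb R^{1+d})$.

*Proof.* (1) The frequencies of $g_n\Pi_nf$ lie in a fixed compact set. So by (2.1) the operators are uniformly bounded, and we may assume $\hat f\in C_c^\infty$. Then convergence holds in $L^4_x$ for each $t$. Stationary phase gives $\|S_n(t)f\|_4^4\lesssim\langle t\rangle^{-2}$ for large $n$, and dominated convergence applies.

(2) In the trivial frame this follows from the $H^\alpha$ bound. In a large frame, fix $R$. Convexity and $\omega_n\to\omega_\infty$ give $|\nabla\omega_n|\ge cR$ on $\{|\eta|\ge R\}$ for large $n$. This region is covered by the four sets $\{\pm\partial_j\omega_n\ge cR/2\}$. By convexity, each of them meets lines parallel to $e_j$ in intervals.

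For $\hat f$ supported in one of these sets, the change of variable $\eta_j\mapsto\omega_n(\eta)$ and Plancherel give
$$\sup_{x_j}\|S_n(t)f\|_{L^2_{t,x'}}\lesssim R^{-1/2}\|f\|_2,$$
where $x'$ is the other coordinate. By (Y3), the norm in (2) is therefore at most $C_E\sum_{j\ge0}\min(R^{-1/2},2^{-j})$, which tends to zero.

(3) The functions $W_n=G_n^{-1}w_n$ are bounded in $L^\infty_tL^2_x\cap L^4_{t,x}$, and $q_n=V_n*|W_n|^2$ is bounded in $L^2_{t,x}$. By (3.1), $\langle W_n(t),\psi\rangle$ is equicontinuous whenever $\hat\psi\in C_c^\infty$. Thus every subsequence has a further subsequence along which $W_n(t)\rightharpoonup W(t)$ for all $t$, and $q_n\rightharpoonup q$.

Then $P_{\le R}W_n$ converges pointwise and boundedly, so (2) gives $W_n\to W$ in $L^2_{\rm loc}$. Hence $q_nW_n\rightharpoonup qW$ in $L^{4/3}_{t,x}$, and
$$i\partial_tW=\omega_\infty(D)W+qW,\qquad W(0)=0.$$

In a large frame, the Strichartz estimate gives $\|W\|_{L^4(J)}\lesssim\|q\|_{L^2(J)}\|W\|_{L^4(J)}$ if $W$ vanishes at an endpoint of $J$. Using successive intervals on which $q$ is small, we get $W=0$.

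In the trivial frame, $W\in L^\infty_tH^\alpha$ and $q\in L^\infty_tL^2_x$, so $\partial_tW\in L^\infty_tH^{-\alpha}$. Since $q$ is real, $\|W(t)\|_2$ is constant, and again $W=0$. ∎

### 3.2. Concentration

The next lemma is a form of the refined Strichartz inequality [1, 5, 14]. Write $f_Q=1_Q(D)f$.

**Lemma 6.** Let $d=2$. Every point of $\mathcal O$ has a neighbourhood with the following property. If $\hat f$ is supported in a dyadic square $Q_0$ inside it, then for some $\vartheta>0$,
$$\|S(t)f\|_{L^4_{t,x}}\lesssim\mu^{\vartheta}\|f\|_2^{1-\vartheta},\qquad \mu=\sup_{Q\subset Q_0\text{ dyadic}}|Q|^{-1/2}\|S(t)f_Q\|_{L^\infty_{t,x}}.$$

*Proof.* Take the Whitney decomposition $(Sf)^2=\sum_{Q\sim Q'}Sf_Q\,Sf_{Q'}$, where $Q,Q'$ have the same side $r$ and distance $\sim r$. On the space-time Fourier support of a summand, $\xi\in Q+Q'$ and $-\tau-2\omega(\xi/2)\sim r^2$, by uniform convexity. These sets have bounded overlap, so
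$$\|Sf\|_4^4\lesssim\sum_{Q\sim Q'}\|Sf_QSf_{Q'}\|_2^2.$$

Tao's bilinear theorem [19, Theorem 1.1 and §9] states that the product of extension operators for two separated pieces of an elliptic surface in $\mathbb R^3$ maps $L^2\times L^2$ to $L^q$ for $q>5/3$. Interpolate this with the trivial bound $L^1\times L^1\to L^\infty$ and rescale. For some $p,q\in(1,2)$ we obtain
$$\|Sf_QSf_{Q'}\|_q\lesssim|Q|^{1-2/q}a_Qa_{Q'},\qquad a_Q=|Q|^{1/2-1/p}\|1_Q\hat f\|_p.$$
Also $\|Sf_QSf_{Q'}\|_\infty\le|Q|\mu^2$. Therefore $\|Sf\|_4^4\lesssim\mu^{4-2q}\sum_Qa_Q^{2q}$. Finally, $\sum_Qa_Q^{2q}\lesssim\|f\|_2^{2q}$ for $1<p<2<2q$, by [1, Theorem 1.3]. ∎

**Lemma 7.** Let $u_n$ be solutions with $\Lambda(u_n)$ bounded and $\|u_n\|_{L^4(I_n)}=1$. After passing to a subsequence and translating each $u_n$ in space and time, we have $0\in I_n$ and $g_n^{-1}u_n(0)\rightharpoonup\phi\ne0$ in $L^2$ for some frame.

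*Proof.* By Corollary 4, $u_n$ is bounded in $X^\alpha(I_n)$. Below, $c$ denotes positive constants independent of $n$.

Let $d=3$. By (2.3), $\|P_{\le R}u_n\|_{L^4(I_n)}\ge1/2$ for some fixed $R$. The $L^{10/3}$ norms are bounded, so $|P_{\le R}u_n|\ge c$ at some point of $I_n\times\mathbb R^3$. Translate this point to the origin and use the trivial frame.

Let $d=2$, and put $h_n=1_{I_n}|u_n|^2u_n$. Then $\iint h_n\bar u_n=1=\|h_n\|_{4/3}$. By (2.3), the frequencies outside a large compact subset of $\mathcal O$ contribute at most $1/2$ to this integral. Here we use that $s_c>0$ when $\alpha<1$. Cover that compact set by finitely many squares as in Lemma 6. Along a subsequence, one of them satisfies
$$\Big|\iint h_n\overline{(u_n)_{Q_0}}\Big|\ge c.$$

The series (Y3) for $(u_n)_{Q_0}$ converges in $L^4$ uniformly in $n$. Hence a single step contributes at least $c$. So for some interval $J_n$, the function
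$$f_n=1_{Q_0}(D)\int_{J_n}S(-t)h_n(t)\,dt$$
satisfies $\|f_n\|_2\ge c$. Also $\|f_n\|_2^2\le\|Sf_n\|_4\lesssim\|f_n\|_2$.

Apply Lemma 6 to $f_n$. After a space-time translation, there are dyadic squares $Q_n\subset Q_0$ such that $|\langle f_n,\psi_n\rangle|\ge c$, where $\hat\psi_n=|Q_n|^{-1/2}1_{Q_n}$. By Hölder's inequality,
$$\|u_n\,S(t)\psi_n\|_{L^2(I_n)}\ge c. \tag{3.2}$$

Along a subsequence, either $Q_n$ is constant or $|Q_n|\to0$. In the first case use the trivial frame. In the second, let $\ell_n=|Q_n|^{-1/2}$ and let $\xi_n$ be the centre of $Q_n$. In both cases $g_n^{-1}\psi_n$ is independent of $n$, and $G_n^{-1}(S\psi_n)$ converges in $L^4$, by Lemma 5(1) in the second case.

Approximate this limit by a bounded function with compact support $E$. Then (3.2) shows that $U_n=G_n^{-1}(1_{I_n}u_n)$ satisfies $\|1_EU_n\|_2\ge c$. By Lemma 5(2), there is a fixed $R$ such that $|P_{\le R}U_n|\ge c$ at some point. Translations of $U_n$ correspond to translations of $u_n$, up to a constant phase. Move this point to the origin and take a weak limit. ∎

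### 3.3. A minimal solution

**Proposition 8.** Suppose that solutions $u_n$ and compact intervals $I_n$ satisfy
$$\limsup\Lambda(u_n)\le\lambda_c,\qquad\|u_n\|_{L^4(I_n)}=1,\qquad\|u_n\|_{L^4([\min I_n,\infty))}\to\infty.$$
Then, along a subsequence, $u_n(t_n,\cdot+x_n)\to\phi$ in $H^\alpha$ for some $t_n\in I_n$ and $x_n\in\mathbb R^d$. The solution with datum $\phi$ has infinite $L^4([0,\infty))$ norm.

*Proof.* Apply Lemma 7. After the translation, $\|u_n\|_{L^4([0,\infty))}\to\infty$.

*Step 1: the profile.* In the trivial frame, $\phi\in H^\alpha$. Put $\phi_n=\phi$, and let $U_n=U$ be the solution of (1.1) with datum $\phi$.

In a large frame, put $\phi_n=g_n\Pi_n\phi$, and let $U$ solve
$$i\partial_tU=\omega_\infty(D)U+H,\qquad H=\|V\|\,|U|^2U,\qquad U(0)=\phi.$$
After a linear change of variables, this is the defocusing cubic NLS on $\mathbb R^2$. Dodson's theorem [6] states that its solutions with $L^2$ data are global and lie in $L^4_{t,x}$. Define
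$$U_n(t)=S_n(t)\Pi_n\phi-i\int_0^tS_n(t-t')\Pi_nH(t')\,dt'.$$
The frequencies of $G_nU_n$ lie in a fixed compact set. By (Y2) and (2.3), $G_nU_n$ is bounded in $X^\alpha(\mathbb R)$, and the integral operator above is uniformly bounded from $L^{4/3}_{t,x}$ to $L^4_{t,x}$. Approximate $H$ by finite sums of products $a(t)f(x)$ of test functions. Lemma 5(1) and Minkowski's inequality then give $U_n\to U$ in $L^4_{t,x}$.

In both cases set $\Phi_n=G_nU_n$ and $H_n=(i\partial_t-\omega(D))\Phi_n$. Then
$$\|H_n-F(\Phi_n)\|_{L^{4/3}_{t,x}}\to0. \tag{3.3}$$
In the trivial frame the difference is zero. In a large frame its norm equals $\|\Pi_nH-(V_n*|U_n|^2)U_n\|_{4/3}$, and both terms converge to $H$.

*Step 2: the remainder.* Let $r_n=u_n(0)-\phi_n$, so that $g_n^{-1}r_n\rightharpoonup0$. We claim that
$$\Lambda(u_n)=\Lambda(\phi_n)+\Lambda(r_n)+o(1). \tag{3.4}$$
In the trivial frame, $r_n\rightharpoonup0$ in $H^\alpha$, and $r_n\to0$ in $L^4_{\rm loc}$ because $\alpha>d/4$. So all cross terms tend to zero. In a large frame, $\hat\phi_n$ is supported in a ball shrinking to $\xi_\infty$. Hence $\|\phi_n\|_4\to0$ and $\|(\omega(D)-\omega(\xi_\infty))\phi_n\|_2\to0$. Since also $\langle r_n,\phi_n\rangle\to0$, (3.4) follows.

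Thus $\limsup\Lambda(r_n)\le\lambda_c-\|\phi\|_2^2<\lambda_c$. For large $n$, the solutions $w_n$ with data $r_n$ are therefore bounded in $X^\alpha(\mathbb R)$. By Lemma 5(3), $W_n=G_n^{-1}w_n\to0$ in $L^2_{\rm loc}$.

*Step 3: $U\notin L^4([0,\infty))$.* Suppose otherwise, and work on $[0,\infty)$. Then $v_n=\Phi_n+w_n$ is bounded in $X^\alpha$. For each fixed $z\in\mathbb R^d$,
$$\|\Phi_n(t,x)w_n(t,x-z)\|_2=\|U_n(t,x)W_n(t,x-z/\ell_n)\|_2\to0,$$
as one sees by approximating $U$ in $L^4$ by test functions.

Each cross term in $F(\Phi_n+w_n)$ is an integral against $V$ of such a product, up to translation and conjugation, times a function bounded in $L^4$. Dominated convergence and (3.3) give
$$F(v_n)-F(w_n)-H_n\to0\quad\text{in }L^{4/3}.$$
Now
$$e_n:=v_n-S(t)u_n(0)+i\mathcal IF(v_n)=i\mathcal I\big(F(v_n)-F(w_n)-H_n\big).$$
By (Y2) and (2.3), $\|P_Ne_n\|_Y\to0$ for each $N$. Also $e_n$ is bounded in $X^{\alpha+\varepsilon_0}$. This follows from Lemma 3 and, in a large frame, from the bounded frequency support of $H_n$. Hence $e_n\to0$ in $X^\alpha$.

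Choose $T_n$ with $\|u_n\|_{L^4([0,T_n])}=1+\sup_m\|v_m\|_{L^4}$. Parts (2) and (3) of Corollary 4 give $\|u_n-v_n\|_{L^4([0,T_n])}\to0$, a contradiction.

By Step 3, the frame is trivial and $\Lambda(\phi)\ge\lambda_c$. Then (3.4) gives $r_n\to0$ in $H^\alpha$. ∎

Since $L(\lambda_c+1/n)=\infty$, Proposition 8 produces a solution $u$ with $\Lambda(u)=\lambda_c$ and $\|u\|_{L^4([0,\infty))}=\infty$. This solution has the following compactness property.

**(C)** For every sequence $s_n\ge0$, there are $x_n$ such that a subsequence of $u(s_n,\cdot+x_n)$ converges in $H^\alpha$.

To see this, we may assume $s_n\to\infty$. Apply Proposition 8 with $u_n=u$ and intervals $I_n$ ending at $s_n$. It gives $t_n\in I_n$ and a limit solution $U$. Choose $T$ with $\|U\|_{L^4([0,T])}>1$. Continuous dependence forces $0\le s_n-t_n\le T$ for large $n$. Along a subsequence $s_n-t_n\to\tau$, and then $u(s_n,\cdot+x_n)\to U(\tau)$.

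### 3.4. The interaction virial identity

Use the unitary Fourier transform. For $0\le\varepsilon\le1$ and $f\in H^\alpha$, put $\rho=|f|^2$ and
$$\zeta_j(\xi)=\hat f(\xi-\tfrac\varepsilon2e_j)\overline{\hat f(\xi+\tfrac\varepsilon2e_j)},\qquad \Omega_j(\xi)=\frac{\omega(\xi+\frac\varepsilon2e_j)-\omega(\xi-\frac\varepsilon2e_j)}{\varepsilon},$$
with $\Omega_j=\partial_j\omega$ when $\varepsilon=0$. For $\varepsilon>0$ define
$$\mathcal A_\varepsilon(f)=\frac1\varepsilon\sum_j\operatorname{Im}\iint\xi_j\,\zeta_j(\xi)\overline{\zeta_j(\eta)}\,d\xi\,d\eta.$$
Then $|\mathcal A_\varepsilon(f)|\lesssim\varepsilon^{-1}\|f\|_{H^\alpha}^4$. For $f\in H^\infty$,
$$\mathcal A_\varepsilon(f)=\sum_j\iint\frac{\sin(\varepsilon(x_j-y_j))}{\varepsilon}\operatorname{Im}(\bar f\partial_jf)(x)\,\rho(y)\,dx\,dy.$$

Let $\nu_j=-z_j\partial_jV$. We claim that
$$\frac d{dt}\mathcal A_\varepsilon(u(t))=\mathcal Q_\varepsilon(u(t)), \tag{3.5}$$
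where
$$\begin{aligned}\mathcal Q_\varepsilon(f)={}&\sum_j\operatorname{Re}\iint\xi_j\big(\Omega_j(\xi)-\Omega_j(\eta)\big)\zeta_j(\xi)\overline{\zeta_j(\eta)}\,d\xi\,d\eta\\&+\frac12\sum_j\iiint\int_0^1\cos\big(\varepsilon(x_j+rz_j-y_j)\big)\,dr\ \rho(x+z)\rho(x)\rho(y)\,dx\,dy\,d\nu_j(z).\end{aligned}$$

First take an $H^\infty$ solution. The linear part of the equation contributes $i\varepsilon\Omega_j\zeta_j$ to $\partial_t\zeta_j$, which gives the first line. The nonlinear part does not change $\rho$, and contributes $-\rho\,(\partial_jV*\rho)$ to $\partial_t\operatorname{Im}(\bar u\partial_ju)$. Symmetrize using the oddness of $\partial_jV$, and write the resulting difference of sines as an integral of cosines. This gives the second line.

The map $(\varepsilon,f)\mapsto\mathcal Q_\varepsilon(f)$ is continuous on $[0,1]\times H^\alpha$. For the first line, the multiplier is continuous in $\varepsilon$ and is $O(\langle\xi\rangle^{2\alpha}\langle\eta\rangle^{2\alpha})$, while $\langle\xi\rangle^{2\alpha}\zeta_j$ varies continuously in $L^1$. For the second, $\nu_j$ is finite and $\rho$ varies continuously in $L^1\cap L^2$. By approximation, (3.5) therefore holds for $H^\alpha$ solutions.

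The functional $\mathcal Q_\varepsilon$ is translation invariant. With $\nu=\sum_j\nu_j\ge0$,
$$\begin{aligned}\mathcal Q_0(f)={}&\frac12\iint(\xi-\eta)\cdot\big(\nabla\omega(\xi)-\nabla\omega(\eta)\big)|\hat f(\xi)|^2|\hat f(\eta)|^2\,d\xi\,d\eta\\&+\frac12\|f\|_2^2\iint\rho(x+z)\rho(x)\,dx\,d\nu(z).\end{aligned}$$
Since $\omega$ is strictly convex, $\mathcal Q_0(f)>0$ for $f\ne0$.

For the minimal solution $u$, there are therefore $\varepsilon,c>0$ with $\mathcal Q_\varepsilon(u(t))\ge c$ for all $t\ge0$. Otherwise $\mathcal Q_{1/n}(u(s_n))\le1/n$ for some $s_n\ge0$, and (C) would give an $f$ with $\|f\|_2=\|u(0)\|_2>0$ and $\mathcal Q_0(f)\le0$.

By (3.5), the bounded function $\mathcal A_\varepsilon(u(t))$ then tends to infinity. This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

Fix a solution $u$. Let $a=\sup_t\|u(t)\|_{H^\alpha}$, so that $a\lesssim\|u_0\|_{H^\alpha}$ by conservation of $\Lambda$.

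### 4.1. Mass in a fast-moving slab

**Lemma 9.** Let $|e|=1$, $c\sim N^{2\alpha-1}$ and $w>0$, and let $J$ be a bounded interval. Put
$$\varphi_b(t,x)=\Big(1+\frac{(x\cdot e-ct-b)^2}{w^2}\Big)^{-1},\qquad\mathcal M(f)=\sup_{b\in\mathbb R}\int_J\int\varphi_b|f|^2\,dx\,dt.$$
Then $\mathcal M(u)\lesssim w/c+|J|N^{-2\alpha}$.

*Proof.* Note that $\mathcal M^{1/2}$ is a seminorm invariant under spatial translations, and that $\mathcal M(u)<\infty$.

Let $g=w\arctan((x\cdot e-ct-b)/w)$. Then $|g|\le2w$, $\partial_tg=-c\varphi_b$ and $\nabla g=\varphi_be$. Differentiate $\int g|u|^2$ in time. The potential $V*|u|^2$ is real and drops out, so
$$c\,\mathcal M(u)\lesssim w+\sup_b\int_J|\langle[\omega(D),g]u,u\rangle|\,dt. \tag{4.1}$$
We claim that for $0<\delta<1$ the last term is at most
$$C(\delta N)^{2\alpha-1}\mathcal M(u)+C_\delta N^{\alpha-1}\big(|J|\mathcal M(u)\big)^{1/2}. \tag{4.2}$$

If $\alpha=1$, it is at most $2\sup_b\int_J\int\varphi_b|u||\nabla u|$, and (4.2) follows.

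If $\alpha<1$, decompose $\omega=\sum_{L\in2^{\mathbb Z}}\omega_L$ smoothly, with $\omega_L$ supported where $|\xi|\sim L$. The kernel $k_L$ of $\omega_L(D)$ satisfies $\int|z||k_L(z)|\,dz\lesssim L^{2\alpha-1}$. Write $g(x-z)-g(x)$ as an integral of $\nabla g$ and apply Cauchy–Schwarz. This gives
$$\int_J|\langle[\omega_L(D),g]f_1,f_2\rangle|\,dt\lesssim L^{2\alpha-1}\mathcal M(f_1)^{1/2}\mathcal M(f_2)^{1/2}.$$
Let $u'$ be a smooth projection of $u$ to $|\xi|\sim L$ such that $\omega_L(D)(u-u')=0$. The form vanishes when both entries are $u-u'$. Also $\mathcal M(u')\lesssim\min(\mathcal M(u),|J|L^{-2\alpha})$. Thus frequency $L$ contributes at most
$$C\min\Big(L^{2\alpha-1}\mathcal M(u),\ L^{\alpha-1}\big(|J|\mathcal M(u)\big)^{1/2}\Big).$$
Splitting the sum at $L=\delta N$ proves (4.2).

Choose $\delta$ small and absorb the first term of (4.2) into (4.1). We get $\mathcal M(u)\lesssim w/c+N^{-\alpha}(|J|\mathcal M(u))^{1/2}$, which implies the lemma. ∎

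### 4.2. Smoothing with the solution as weight

Let $I$ be an interval with $|I|\le T$, where $T\ge1$. Define
$$\beta_N(g)=\sup\big\{\|g\,S(t)f\|_{L^2(I)}:\ \|f\|_2\le1,\ \operatorname{supp}\hat f\subset\{N/2\le|\xi|\le2N\}\big\}.$$

**Lemma 10.** Let $N\ge64$ and $\mathcal L=\log(NT)$. In case (a) of Theorem 2, there is $\varepsilon_1=\varepsilon_1(d,\alpha)\in(0,1)$ such that
$$\beta_N(u)\lesssim\mathcal L^2N^{-\varepsilon_1}. \tag{4.3}$$
If $d=2$, then with $\gamma=2\alpha(2\alpha-1)$,
$$\beta_N(u)\lesssim\mathcal L^3(T/N^\gamma)^{1/(4\alpha)}. \tag{4.4}$$

*Proof.* Let $K\le N/64$. Apply (2.5) and Corollary 4(2) on unit intervals. For $f$ of frequency $\sim N$ and any interval $J$, this gives
$$\|u_KS(t)f\|_{L^2(J)}^2\lesssim(1+|J|)K^{d-1-2\alpha}N^{1-2\alpha}(\log N)^4\|f\|_2^2. \tag{4.5}$$

For long times we use a $TT^*$ argument. Cover the annulus by a grid of cubes $Q$ of side $K$, with centres $\xi_Q$. The products $u_KS(t)f_Q$ are almost orthogonal in $L^2_x$. So it suffices to bound the operator
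$$\mathcal Tf=1_Iu_K\,S(t)\chi((D-\xi_Q)/K)f$$
uniformly in $Q$. The kernel of $\mathcal T\mathcal T^*$ is $u_K(t,x)\,\mathcal K(t-t',x-x')\,\overline{u_K(t',x')}$, where
$$\mathcal K(t,x)=(2\pi)^{-d}\int e^{i(x\cdot\xi-t\omega(\xi))}\chi^2((\xi-\xi_Q)/K)\,d\xi.$$

Put $\tau_0=K^{-2}N^{2-2\alpha}$ and substitute $\xi=\xi_Q+K\eta$. Up to a constant, the phase becomes
$$K(x-t\nabla\omega(\xi_Q))\cdot\eta-(t/\tau_0)\Psi(\eta),$$
where $\Psi$ has uniformly bounded derivatives and a uniformly positive Hessian. Stationary and non-stationary phase give, when $\max(|t|,\tau_0)\sim\tau$,
$$|\mathcal K(t,x)|\lesssim N^{d(1-\alpha)}\tau^{-d/2}\Big(1+\frac{|x-t\nabla\omega(\xi_Q)|}{w}\Big)^{-2},\qquad w=\tau KN^{2\alpha-2}.$$

By Cauchy–Schwarz, the part of $\mathcal T\mathcal T^*$ on any symmetric set of pairs $(t,t')$ has norm at most
$$\sup_{t,x}\iint|\mathcal K(t-t',x-x')|\,|u_K(t',x')|^2\,dx'\,dt',$$
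with the integral restricted to that set.

Consider the region $\tau\le\max(|t-t'|,\tau_0)<2\tau$, where $\tau=2^j\tau_0$ and $j\ge0$. Apply Lemma 9 with $ce=\nabla\omega(\xi_Q)$ and $|J|\sim\tau$. Since $w/c\sim\tau K/N$ and $N^{-2\alpha}\le K/N$, we get $\mathcal M(u_K)\lesssim\mathcal M(u)\lesssim\tau K/N$. Trivially, also $\mathcal M(u_K)\lesssim\tau K^{-2\alpha}$. So this region contributes at most
$$CN^{d(1-\alpha)}\tau^{1-d/2}m_K,\qquad m_K=\min(K/N,\,K^{-2\alpha}). \tag{4.6}$$
Only $O(\mathcal L)$ values of $\tau$ occur.

*Dimension two.* Summing (4.6) gives
$$\beta_N(u_K)^2\lesssim\mathcal LN^{2-2\alpha}m_K\le\mathcal LN^{(2-4\alpha^2)/(1+2\alpha)}. \tag{4.7}$$
The last exponent is negative when $\alpha>1/\sqrt2$. Combining the first inequality with (4.5) also gives
$$\beta_N(u_K)^2\lesssim\mathcal L^4N^{1-2\alpha}\min(K,TK^{1-2\alpha})\le\mathcal L^4N^{1-2\alpha}T^{1/(2\alpha)}. \tag{4.8}$$

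*Dimension three.* Divide time into intervals of length $\tau_1=(N/K)^{2-2\alpha}\ge1$. By (4.5), the part of $\mathcal T\mathcal T^*$ coupling equal or adjacent intervals has norm $O(N^{3-4\alpha}(\log N)^4)$. On the remaining part, $|t-t'|\ge\tau_1$. Using (4.6) and $m_K\le K^{1/2-\alpha}N^{-1/2}$, its norm is at most
$$CN^{3-3\alpha}\tau_1^{-1/2}m_K\lesssim(NK)^{3/2-2\alpha}.$$
Since $\alpha>3/4$, we conclude that
$$\beta_N(u_K)^2\lesssim N^{-(4\alpha-3)/2}. \tag{4.9}$$

*High frequencies.* For the weight $u_{>N/64}$, use $O(1)$ cubes of side $N/64$, so that $\tau_0\sim N^{-2\alpha}$. The bound $\|u_{>N/64}(t)\|_2^2\lesssim N^{-2\alpha}$ gives (4.6) with $N^{-2\alpha}$ in place of $m_K$. Hence
$$\beta_N(u_{>N/64})^2\lesssim\mathcal LN^{d-4\alpha}.$$

Combining this with (4.7)–(4.9), summed over the $O(\log N)$ values of $K$, proves the lemma. ∎

### 4.3. Recursion in frequency

Put $y_N=\|u_N\|_{Y(I)}$. Apply (Y3) to $u_N/y_N$. By the definition of $\beta_N$ and Bernstein's inequality, its $j$-th piece satisfies $B(v^j,u)\lesssim\min(\beta_N(u),\,2^{-j}N^{d/2}T^{1/2})$. Summing in $j$ gives
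$$B(u_N,u)\lesssim\big(\beta_N(u)\log(NT)+N^{-1}\big)y_N. \tag{4.10}$$

**Lemma 11.** Let $0<\varepsilon<1$, let $n\ge1$ be an integer, and let the dyadic number $N_0$ be sufficiently large, depending only on $\varepsilon,d,\alpha,V,s,A$. Suppose that
$$\beta_N(u)\log(NT)\le N^{-\varepsilon}\quad\text{for }N\ge N_0,\qquad N_0^{n\varepsilon}\ge T.$$
Then, with $N_1=16^nN_0$ and any $t_0\in I$,
$$\sum_{N\ge N_1}N^{2s}y_N^2\lesssim\|u(t_0)\|_{H^s}^2+N_1^{2(s-\alpha)}a^2.$$

*Proof.* For an atom $f$, we have $B(P_Nf,u)\lesssim\beta_N(u)$. So (2.6) and (4.10) give, for $N\ge16N_0$,
$$y_N\le\|u_N(t_0)\|_2+CN^{-\varepsilon}\sum_{M>N/16}M^{-\varepsilon}y_M\le\|u_N(t_0)\|_2+N^{-\varepsilon}\sup_{M>N/16}y_M. \tag{4.11}$$
Thus $z(N)=N^\alpha\sup_{M\ge N}y_M$ satisfies
$$z(N)\le Ca+N_0^{-\varepsilon/2}z(N/16)\qquad(N\ge16N_0).$$
By (Y1) and the bounds on unit intervals, $z(N)\lesssim T^{1/2}a$ for every $N$. Iterating $n$ times gives $z(N_1)\lesssim a$.

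Let $\Sigma^2$ be the sum in the statement. It is finite by Corollary 4. Its terms with $N<16N_1$ contribute $O(N_1^{2(s-\alpha)}a^2)$. For $N\ge16N_1$, (4.11) gives
$$N^sy_N\le N^s\|u_N(t_0)\|_2+16^sN^{-\varepsilon}\Sigma.$$
Square, sum over $N$, and absorb the last term. ∎

### 4.4. Proof of Theorem 2(a)

By time reversal, it suffices to consider $I=[0,T]$ with $T\ge2$. Take
$$\varepsilon=\varepsilon_1/2,\qquad n=\big\lceil(\varepsilon^{-1}\log T)^{1/2}\big\rceil+n_0,\qquad N_0=16^n.$$
Then $N_0^{n\varepsilon}\ge T$, and $\log(NT)\lesssim(\log N)^2$ for $N\ge N_0$. By (4.3), Lemma 11 applies if $n_0$ is large, independently of $T$.

The frequencies below $N_1$ contribute $O(N_1^{s-\alpha}a)$ to the $H^s$ norm. Therefore
$$\sup_{0\le t\le T}\|u(t)\|_{H^s}\lesssim\|u_0\|_{H^s}+N_1^{s-\alpha}a,\qquad N_1=256^n\lesssim e^{c\sqrt{\log T}}.$$
This proves (a). ∎

### 4.5. Proof of Theorem 2(b)

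Now $d=2$ and $\alpha\le1/\sqrt2$. The latter condition is equivalent to $\gamma\le2-2\alpha$. Put $\sigma=2\alpha-1$ and fix $0<\gamma'<\gamma$.

If $|J|\le N^{\gamma'}$, $t_0\in J$ and $r\in\{\alpha,s\}$, then
$$\sum_{M\ge N}M^{2r}\|u_M\|_{Y(J)}^2\lesssim\|u(t_0)\|_{H^r}^2+N^{2(r-\alpha)}a^2. \tag{4.12}$$
For large $N$, this follows from (4.4) and Lemma 11, with $\varepsilon=(\gamma-\gamma')/4$, a fixed $n>\gamma/\varepsilon$, and $N_0=16^{-n}N$. For bounded $N$, it follows from Corollary 4.

Let $R$ be a large dyadic number, and let $J=[t_0,t_1]$ with $|J|\le(R/64)^{\gamma'}$. All space-time norms below are taken on $J$. For $N\ge R$, put $\tilde y_N=\sum_{M>N/64}\|u_M\|_Y$. We shall prove
$$\big|\,\|u_N(t_1)\|_2^2-\|u_N(t_0)\|_2^2\,\big|\lesssim N^{-\sigma}\tilde y_N^2. \tag{4.13}$$

For $K\le N$, divide $J$ into $O((N/K)^{\gamma'})$ intervals of length at most $K^{\gamma'}$. By (4.12) and (Y1), $\|u_K\|_Y\lesssim K^{-\alpha}(N/K)^{\gamma'/2}$. Since $\gamma'/2<1-\alpha$,
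$$\sum_{K\le N}K\|u_K\|_Y\lesssim N^{1-\alpha}. \tag{4.14}$$

Write $l=P_{\le N/64}u$, $h=u-l$ and $\tilde u=(P_{\le4N}-P_{\le N/8})u$. By (4.4) and (4.10),
$$B(h,u)+B(\tilde u,u)\lesssim\tilde y_N. \tag{4.15}$$
By (2.5), (4.12) and (4.14),
$$B(u_N,h)+N^{-1}B(\tilde u,\nabla l)\lesssim N^{-\sigma}\tilde y_N. \tag{4.16}$$

The increment in (4.13) equals $2\operatorname{Im}\int_J\langle F(l+h),P_N^2u\rangle\,dt$. The term $F(l)$ contributes zero. Terms with at least two factors $h$ are bounded by $CB(u_N,h)B(h,u)\lesssim N^{-\sigma}\tilde y_N^2$. In the terms with exactly one factor $h$, Fourier supports allow us to replace $h$ by $\tilde u$. These terms are of two kinds.

*Terms linear in $\tilde u$.* The operator $\mathcal H_lf=\mathcal N(l,l,f)+\mathcal N(f,l,l)$ is symmetric, because $V$ is real and even. So these terms contribute, in absolute value,
$$\Big|\int_J\langle[P_N^2,\mathcal H_l]\tilde u,\tilde u\rangle\,dt\Big|.$$
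Let $k$ be the kernel of $P_N^2$, and let $T_z$ denote translation by $z$. Then
$$[P_N^2,\mathcal H_l]=\int k(z)\,(\mathcal H_{T_zl}-\mathcal H_l)\,T_z\,dz,\qquad\int|z||k(z)|\,dz\lesssim N^{-1}.$$
Write $T_zl-l$ as an integral of $\nabla l$. By (2.4), (4.15) and (4.16), the contribution is at most
$$CN^{-1}B(\tilde u,\nabla l)B(\tilde u,l)\lesssim N^{-\sigma}\tilde y_N^2.$$

*The conjugate-linear term.* This is $\int_J\langle\mathcal N(l,\tilde u,l),P_N^2\tilde u\rangle\,dt$. Extend all factors by zero outside $J$, and let $\lambda=(N/32)^{2\alpha}$.

For $v\in Y(J)$, the function $g(t)=S(-t)v(t)$ satisfies $\|g(\cdot+r)-g\|_{L^2_{t,x}}^2\lesssim|r|\,\|v\|_Y^2$. Average over $0<r<1/\lambda$ and use Plancherel. It follows that the part of $v$ with $|\tau+\omega(\xi)|\ge\lambda/2$ has $L^2_{t,x}$ norm $O(N^{-\alpha}\|v\|_Y)$.

On the spatial Fourier support of $l$ we have $\omega\le\lambda$. On that of $\tilde u$ we have $4\lambda\le\omega\le C\lambda$. Choose smooth time-frequency cutoffs at scale $\lambda$:

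- $\Theta_1$ equals $1$ on $[-3\lambda/2,3\lambda/2]$ and is supported in $[-2\lambda,2\lambda]$;
- $\Theta_2$ equals $1$ on $[-2C\lambda,-7\lambda/2]$ and is supported in $[-3C\lambda,-3\lambda]$.

If we replace both factors $l$ by $\Theta_1l$ and both factors $\tilde u$ by $\Theta_2\tilde u$, the integral vanishes, since the total time frequency is at least $2\lambda$. For the remainders, the bound just proved, Bernstein's inequality and (4.14) give
$$\|(1-\Theta_2)\tilde u\|_{L^2_{t,x}}\|l\|_{L^\infty_{t,x}}+\|(1-\Theta_1)l\|_{L^2_tL^\infty_x}\|\tilde u\|_{L^\infty_tL^2_x}\lesssim N^{-\alpha}N^{1-\alpha}\tilde y_N=N^{-\sigma}\tilde y_N.$$
So in each remaining term, one high–low pair has $B\lesssim N^{-\sigma}\tilde y_N$. The other has $B\lesssim\tilde y_N$ by (4.15). This proves (4.13).

Finally, put
$$\mathcal E(t)=\sum_{N\ge R}N^{2s}\|u_N(t)\|_2^2+R^{2(s-\alpha)}a^2,$$
so that $\|u(t)\|_{H^s}^2\lesssim\mathcal E(t)$. Young's inequality for sequences and (4.12) give $\sum_{N\ge R}N^{2s}\tilde y_N^2\lesssim\mathcal E(t_0)$. Hence (4.13) yields
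$$\mathcal E(t_1)\le(1+CR^{-\sigma})\,\mathcal E(t_0).$$
Iterating $O(R^\sigma)$ times gives $\mathcal E(t)\lesssim\mathcal E(0)$ for $0\le t\le R^{\gamma'+\sigma}$. Negative times follow by time reversal.

Choose $R\sim(1+|t|)^{1/(\gamma'+\sigma)}$. Since $\gamma+\sigma=4\alpha^2-1$ and $\gamma'<\gamma$ is arbitrary, (b) follows. ∎
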